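# Laminates Do Not Generate the $H$-Closure of Two Conductors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mixtures of two anisotropic materials are considered for the scalar conductivity equation with real, symmetric, positive definite coefficients. It is proved that in every sufficiently large dimension there are two such materials, arbitrarily close to each other, whose $H$-closure is strictly larger than their lamination closure. The gap persists if laminations are replaced by arbitrary periodic cells depending on a bounded number of variables. As a consequence, laminates can fail to minimize, or to maximize, the principal Dirichlet eigenvalue among homogeneous composites of a given proportion. The proof shows that extra space dimensions allow two moments of a two-phase geometry to detect the whole distribution of a periodic Hessian.

**Keywords:** $H$-closure, two-phase composite, laminate, principal eigenvalue, quasiconvexity.

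**AMS Mathematics Subject Classification.** 35B27, 35P05, 49J45, 74Q20.

## 1 Introduction

Let two heat conducting materials have positive definite conductivities $A_0,A_1\in\mathbb S^n$, where $\mathbb S^n$ denotes the symmetric $n\times n$ matrices. Mix them finely, without rotating them. If $A_1$ occupies a periodic set with characteristic function $\chi$ on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$, the mixture behaves like a homogeneous material $A^*$, given by
$$
e\cdot A^*e=\min_{\varphi\in H^1(\mathbb T^n)}\int_{\mathbb T^n}(e+\nabla\varphi)\cdot\big[A_0+\chi(A_1-A_0)\big](e+\nabla\varphi)\,dx .
$$
A body $\Omega$ made of a homogeneous material $C$, with its boundary held at temperature zero, cools at the rate $\lambda_C$. This is the principal Dirichlet eigenvalue of $-\nabla\cdot(C\nabla)$ on $\Omega$.

Mixing can be iterated. For $1\le d\le n$, define *$d$-composites* recursively. The two pure materials are $d$-composites. Given $d$-composites with effective matrices $C_1,\dots,C_r$, a measurable partition $\omega_1,\dots,\omega_r$ of $\mathbb T^d$, and $P\in\mathbb R^{d\times n}$ of rank $d$, fill the set $\{x: Px\in\omega_i\}$ with the $i$-th composite. The result is a $d$-composite, whose effective matrix $C$ is given by
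$$
e\cdot Ce=\min_{\varphi\in H^1(\mathbb T^d)}\sum_{i=1}^r\int_{\omega_i}(e+P^{\rm T}\nabla\varphi)\cdot C_i(e+P^{\rm T}\nabla\varphi)\,dy.\tag{1.1}
$$
Its *fraction* is the total proportion of $A_1$. The $1$-composites are the hierarchical laminates, of arbitrary rank and with arbitrary normals. We call $n$-composites simply *composites*.

Let $G^d$ be the closure of the set of effective matrices of $d$-composites, and let $G^d_\theta$ be the corresponding set at fraction $\theta$. Put $G=G^n$ and $G_\theta=G^n_\theta$. Then $G$ is the $H$-closure $\overline{\{A_0,A_1\}}^{\,H}$ (see [2, Chapter 2]), and $G^1$ is the lamination closure. Two questions arise.

**Problem (G).** Is $G^1=G$ for every pair $A_0,A_1$?

**Problem (Λ).** Are the minimum and the maximum of $\lambda_C$ over $C\in G_\theta$ always attained in $G^1_\theta$?

The set $G$ is the control set in the relaxed eigenvalue problem of Lou and Yong [9]. They allow non-comparable $A_0,A_1$, and note that sequential laminates with a fixed matrix phase need not exhaust $G$. Both problems have a positive answer for isotropic phases (Tartar [16], Lurie–Cherkaev [10]) and for ordered phases (Grabovsky [6]). The answer is also positive for all pairs in the plane (Grabovsky [6], Nesi [14]; see [3, Theorem 12]). To our knowledge, the case of non-comparable phases has remained open in every dimension $n\ge3$.

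Laminates are known to be insufficient when more is measured than one scalar conductivity. Milton [11, Section 31.9] showed this for seven elastic phases, using Šverák's example [15], and Grabovsky [7] showed it for coupled fields. Milton [12] then asked about two phases. For planar systems, negative answers were recently given by Cao with sixteen potentials (as reported in [3]) and by Bogdan [3] with two. Bogdan [4] also separated a three-dimensional cell from all laminates by testing it at several contrasts simultaneously.

We show that one potential, one real contrast and two phases are enough.

**Theorem 1.1.** *For every $d\ge1$ there is $n_d$ with the following property. For each $n\ge n_d$ there are an invertible $D\in\mathbb S^n$, a characteristic function $\chi$ on $\mathbb T^n$ with mean $\theta\in(0,1)$, and $c>0$ such that, for all small $\varepsilon\ne0$, the effective matrix $A^*$ of $\chi$ for*
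$$A_0=I,\qquad A_1=I+\varepsilon D$$
*satisfies the following.*

(i) *$A^*\notin G^d$. In particular, $G^1\ne G$.*

(ii) *There are positive definite matrices $\Sigma_\varepsilon$, tending to $D^{-2}$ as $\varepsilon\to0$, such that*
$$\varepsilon^{-3}\operatorname{tr}\big[\Sigma_\varepsilon(C-A^*)\big]\ge c,\qquad\forall C\in G^d_\theta .$$

Part (ii) says that the periodic composite beats every laminate of the same fraction in a sum of $n$ energies. It also answers Problem (Λ).

**Theorem 1.2.** *Let $n\ge n_d$ and $\Omega=(0,1)^n$. There are $A_0,A_1$ and $\theta$ such that*
$$\min_{C\in G_\theta}\lambda_C<\min_{C\in G^d_\theta}\lambda_C .$$
*For another pair $A_0,A_1$,*
$$\max_{C\in G_\theta}\lambda_C>\max_{C\in G^d_\theta}\lambda_C .$$

These results come from a general principle, Theorem 5.2. A class of microstructures that is closed and convex, stable under restriction to subspaces, and generates the $H$-closure of every pair of conductors must generate the distribution of every periodic Hessian.

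The difficulty is that one effective matrix carries little information. Up to third order in $\varepsilon$, the inequality in (ii) sees the geometry only through $\theta$ and two matrices $M$ and $Z$, defined in (2.1) below. We obtain further information from extra space dimensions. Three additional dimensions allow one more moment of the original geometry to be recovered from $M$ and $Z$. Once all quadratic moments are available, dilute layers in further dimensions recover the whole distribution.

Section 2 collects the tools, and Section 3 proves a rigidity lemma. Section 4 carries out the recovery just described. Section 5 returns to conductivity and proves the two theorems. Section 6 contains some remarks.

## 2 Hessian Measures and Their Properties

All probability measures below have finite moments of every order. Convergence of measures means convergence of the integrals of all continuous functions of polynomial growth. A family whose moments of each order are bounded is relatively compact. We write $X$ for the variable in $\mathbb S^n$, and $\mathbb E$ or $\mathbb E_\nu$ for integration.

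Let $\mathscr H_n$ be the closed convex hull of the laws of $\nabla^2u$, $u\in C^\infty(\mathbb T^n)$. For vectors $b_i,c_j$, write
$$[b_1,\dots,b_r\,|\,c_1,\dots,c_r]=\det(b_i\cdot c_j).$$

**Proposition 2.1.** *Let $\nu\in\mathscr H_n$.*

(i) *$\mathbb E|X|^p\le C_{n,p}\,\mathbb E|\operatorname{tr}X|^p$ for $2\le p<\infty$.*

(ii) *$\mathbb E[Xa_1,\dots,Xa_r\,|\,c_1,\dots,c_r]=0$ for all $r\ge1$ and all constant vectors $a_i,c_j$.*

(iii) *For every $Q\in\mathbb R^{n\times k}$, the law of $Q^{\rm T}XQ$ belongs to $\mathscr H_k$.*

(iv) *Let $P$ and $\omega_i$ be as in (1.1), let $u\in W^{2,p}(\mathbb T^d)$ for all $p<\infty$, and let $\nu_i\in\mathscr H_n$. Choose $y$ uniformly in $\mathbb T^d$ and, when $y\in\omega_i$, choose $X'$ with law $\nu_i$. Then the law of $P^{\rm T}\nabla^2u(y)P+X'$ belongs to $\mathscr H_n$.*

*Proof.* For smooth periodic Hessians, (i) is the Calderón–Zygmund inequality, and (ii) holds because minors of a gradient are divergences. Both pass to the closed convex hull.

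For an integer matrix $Q$, (iii) follows by averaging the Hessian laws of $x\mapsto u(y+Qx)$ over $y$. Scaling and approximation give the general case.

The law in (iv) is continuous in $P,u,\nu_i$ and affine in each $\nu_i$. We may therefore assume that $P$ is an integer matrix, $u$ is smooth, and $\nu_i$ is the law of a smooth Hessian $\nabla^2u_i$. Take the Hessian law of
$$u(Px)+j^{-2}\sum_i\zeta_i(x)u_i(jx),$$
where the $\zeta_i$ are smooth. Let $j\to\infty$, and then let $\zeta_i$ tend boundedly and a.e. to the characteristic function of $\{Px\in\omega_i\}$. $\square$

Let $\mathscr H_n(\theta)$ consist of those $\nu\in\mathscr H_n$ for which
$$\chi:=\theta+\operatorname{tr}X\in\{0,1\}\quad\text{a.s.}$$
By (i), if $\nu_j\in\mathscr H_n(\theta_j)$ and $\theta_j\to\theta$, then a subsequence converges to an element of $\mathscr H_n(\theta)$. By (ii), $\mathbb EX=0$ and $\mathbb EX^2=\mathbb E[(\operatorname{tr}X)X]$. For $\nu\in\mathscr H_n(\theta)$ we define
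$$M(\nu)=\mathbb EX^2=\mathbb E[\chi X],\qquad Z(\nu)=\mathbb E[\chi X^2].\tag{2.1}$$
Note that $\mathbb E\chi=\theta$ and $\operatorname{tr}M=\theta(1-\theta)$.

For $\vartheta\in L^\infty(\mathbb T^n)$, put $\Gamma\vartheta=\nabla^2u$, where $u$ is periodic and $\Delta u=\vartheta-\int\vartheta$. Let $\mathscr P_n(\theta)\subset\mathscr H_n(\theta)$ be the set of limits of laws of $\Gamma\chi_j$, where the $\chi_j$ are characteristic functions with $\int\chi_j\to\theta$.

The next lemma is the usual construction of fine layers with variable fraction and normal.

**Lemma 2.2.** *Let $\vartheta:\mathbb T^n\to[0,1]$ and $\eta:\mathbb T^n\to S^{n-1}$ be measurable. On $\mathbb T^n\times(0,1)$ put $\chi(x,s)=\mathbf 1_{\{s<\vartheta(x)\}}$. Then the law of*
$$X=\Gamma\vartheta+(\chi-\vartheta)\,\eta\eta^{\rm T}$$
*belongs to $\mathscr P_n(\int\vartheta)$.*

*Proof.* By approximation, assume that $\vartheta$ takes finitely many values and that $\eta=m/|m|$, where $m(x)$ takes finitely many values in $\mathbb Z^n\setminus\{0\}$. Let $s_j(x)$ be the fractional part of $j\,m(x)\cdot x$, and put $\chi_j(x)=\chi(x,s_j(x))$.

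For $a\in L^2(\mathbb T^n)$ and a fixed integer vector $m\neq0$, Plancherel's theorem gives
$$\Gamma\big(ae^{2\pi ijm\cdot x}\big)-ae^{2\pi ijm\cdot x}\,\frac{mm^{\rm T}}{|m|^2}\to0\quad\text{in }L^2 .$$
Expanding $\chi-\vartheta$ in a Fourier series in $s$, we obtain $\Gamma\chi_j-X(x,s_j(x))\to0$ in $L^2$. The law of $X(x,s_j(x))$ tends to that of $X$, and all moments are bounded. $\square$

The following lemma contains a form of Müller's theorem on diagonal matrices [13] (see also [8]). We prove it by heat flow, a method used for a different quasiconvexity problem in [5].

**Lemma 2.3.** *Let $\nu\in\mathscr H_{k+N}$ be concentrated on the matrices $\operatorname{diag}(Y,f_1,\dots,f_N)$, with $Y\in\mathbb S^k$ and $f_i\in\mathbb R$. There is a finite measure $\gamma$ with finite moments, in the variables $(Y,f_1,\dots,f_N)$, $T=(T_1,\dots,T_k)\in(\mathbb S^k)^k$ and $\tau\in\mathbb R^N$, such that*
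$$\mathbb E\Phi-\Phi(0)=\int\Big[\sum_{l=1}^kD_Y^2\Phi(T_l,T_l)+\sum_{i=1}^N\tau_i^2\,\partial_{f_i}^2\Phi\Big]d\gamma\tag{2.2}$$
*for every $C^2$ function $\Phi(Y,f_1,\dots,f_N)$ whose second derivatives have polynomial growth. Moreover, with $|\operatorname{tr}T|^2=\sum_l(\operatorname{tr}T_l)^2$,*
$$\int\rho\,|T|^2d\gamma=\int\rho\,|\operatorname{tr}T|^2d\gamma\tag{2.3}$$
*for every polynomial $\rho(f_1,\dots,f_N)$.*

*Proof.* Put $n=k+N$. For $u\in C^\infty(\mathbb T^n)$ let $U=e^{s\Delta}u$. Let $\gamma_u$ be the image of $|\nabla^3U|^2dx\,ds$ under the map
$$(x,s)\mapsto(X,S)=\big(\nabla^2U,\ \nabla^3U/|\nabla^3U|\big).$$
Write $S_l=(S_{abl})_{a,b}$. For a function $\Phi$ on $\mathbb S^n$, differentiation of $\int\Phi(\nabla^2U)\,dx$ in $s$ gives
$$\int\Phi(\nabla^2u)\,dx-\Phi(0)=\int\sum_{l=1}^nD^2\Phi(X)(S_l,S_l)\,d\gamma_u.\tag{2.4}$$

Let $T$ be the part of $S$ with all three indices at most $k$. With subscripts denoting derivatives and sums over $a,b,l\le k$,
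$$\sum(U_{abl}^2-U_{aal}U_{bbl})=\sum\partial_a(U_{bl}U_{abl}-U_{al}U_{bbl}).$$
Multiply by $\rho$, evaluated at the last $N$ diagonal entries of $\nabla^2U$, and integrate by parts. This gives
$$\Big|\int\rho\,\big(|T|^2-|\operatorname{tr}T|^2\big)d\gamma_u\Big|\le C\int|\nabla\rho|\,|X|\sum_{a\le k,\ i\le N}|S_{a,k+i,k+i}|\,d\gamma_u.\tag{2.5}$$

Now approximate $\nu$ by convex combinations of Hessian laws, and form the same combinations of the $\gamma_u$. Taking $\Phi=(1+|X|^2)^p$ in (2.4) bounds all their moments. Hence a subsequence converges to a measure $\gamma$ satisfying (2.5), and satisfying (2.4) with left side $\mathbb E\Phi-\Phi(0)$.

Take for $\Phi$ the sum of the squares of the entries outside the diagonal blocks. It follows that every $S_l$ is block diagonal, $\gamma$-a.e. Since $S$ is a symmetric tensor, its only nonzero entries are those of $T$ and $\tau_i:=S_{k+i,k+i,k+i}$. Thus (2.4), applied to functions of the diagonal blocks, becomes (2.2), and (2.5) becomes (2.3). $\square$

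## 3 Rigidity of a Mixture of Two Simple Laminates

Start with a two-phase geometry. Replace one phase by a simple laminate of fraction $\theta_1$ and the other by a simple laminate of fraction $\theta_2$, layered in new directions. The resulting field satisfies (3.1) below, with $\psi$ the characteristic function of the original geometry. We show that these relations, which are affine on each phase, force such a two-level structure.

**Lemma 3.1.** *Let $\nu$ be as in Lemma 2.3. Let $0<\theta_2<\theta_1<1$, $\delta=\theta_1-\theta_2$, and $\theta\in(0,1)$. Let $f$ be the sum of some of the $f_i$ and $g$ the sum of the others. Put*
$$\psi=\theta+\operatorname{tr}Y,\qquad \chi=\theta_2+\delta\psi+f+g.$$
*Suppose that, almost surely,*
$$\chi\in\{0,1\},\qquad f=(\chi-\theta_1)\psi,\qquad g=(\chi-\theta_2)(1-\psi).\tag{3.1}$$
*Then $\psi\in\{0,1\}$ a.s., and $\mathbb E[\chi\,|\,Y]=\theta_2+\delta\psi$.*

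*Proof.* For functions of $(\psi,f,g)$, formula (2.2) reads
$$\mathbb E\Phi-\Phi(\theta,0,0)=\int\partial_\psi^2\Phi\,d\gamma_\psi+\int\partial_f^2\Phi\,d\gamma_f+\int\partial_g^2\Phi\,d\gamma_g.\tag{3.2}$$
Here the three measures are nonnegative, and $\gamma_\psi=|\operatorname{tr}T|^2\gamma$. By (3.1),
$$
\begin{gathered}
f(1-\psi)=(\chi-\theta_1)\psi(1-\psi),\qquad g\psi=(\chi-\theta_2)\psi(1-\psi),\\
fg=(\chi-\theta_1)(\chi-\theta_2)\psi(1-\psi).
\end{gathered}\tag{3.3}
$$
Put $\beta_i=\theta_i(1-\theta_i)/\delta$ and
$$q(\psi,f,g)=fg+\beta_2f(1-\psi)-\beta_1g\psi .$$
Checking $\chi=0$ and $\chi=1$ in (3.3) shows that $q=0$ a.s. Also, $q(\theta,0,0)=0$, and $q$ is affine in each variable.

Taking $\Phi=q^2$ in (3.2), we find that $\gamma_\psi,\gamma_f,\gamma_g$ are concentrated on the closed set
$$K=\{\partial_\psi q\cdot\partial_fq\cdot\partial_gq=0\}.$$
This set contains $(\theta,0,0)$. Testing (3.2) with functions supported outside $K$ shows that $(\psi,f,g)\in K$ a.s. Under (3.1),
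$$
\begin{gathered}
\partial_fq=(\chi-\theta_2+\beta_2)(1-\psi),\qquad \partial_gq=(\chi-\theta_1-\beta_1)\psi,\\
\partial_\psi q=-\beta_2(\chi-\theta_1)\psi-\beta_1(\chi-\theta_2)(1-\psi).
\end{gathered}
$$
Since $\beta_2>\theta_2$ and $\beta_1>1-\theta_1$, the first two derivatives vanish only at $\psi=1$ and $\psi=0$, respectively. For fixed $\chi$, the third is a nonzero affine function of $\psi$. Thus, on each of the events $\chi=0$ and $\chi=1$, the variable $\psi$ takes at most one value outside $\{0,1\}$.

By (3.2), $\mathbb E[f(1-\psi)]=\mathbb E[g\psi]=0$. Together with (3.3), this shows that $\psi(1-\psi)$ has integral zero over each of the two events. The exceptional values therefore have probability zero, so $\psi\in\{0,1\}$ a.s.

Now $\Phi=f^2(1-\psi)^2$ vanishes a.s. and is convex in each variable. Hence (3.2) gives $\int f^2|\operatorname{tr}T|^2d\gamma=0$, and (2.3) gives $\int f^2|T|^2d\gamma=0$. The function $g^2\psi^2$ gives the same conclusion for $g$. For $\phi\in C_c^\infty(\mathbb S^k)$, formula (2.2) now yields
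$$\mathbb E[(f+g)\phi(Y)]=\int(f+g)\sum_lD^2\phi(T_l,T_l)\,d\gamma=0 .$$
This is the second assertion. $\square$

A polynomial like $q$, affine in each variable and vanishing on two skew lines, also appears in [3, Section 3.2]. There it serves to exclude laminates.

## 4 Recovery of a Microstructure from Two Moments

**Definition 4.1.** A *stable class* $\mathscr C$ is a sequence of closed convex sets $\mathscr C_n\subset\mathscr H_n$ such that the law of $Q^{\rm T}XQ$ belongs to $\mathscr C_k$ whenever the law of $X$ belongs to $\mathscr C_n$ and $Q\in\mathbb R^{n\times k}$. We write $\mathscr C_n(\theta)=\mathscr C_n\cap\mathscr H_n(\theta)$.

The main step of the paper is the following.

**Theorem 4.2.** *Let $\mathscr C$ be a stable class. Suppose that, for every $n$ and every characteristic function on $\mathbb T^n$ with mean $\theta\in(0,1)$, some $\nu\in\mathscr C_n(\theta)$ has the same $M$ and $Z$ as the law of its image under $\Gamma$. Then $\mathscr C_n=\mathscr H_n$ for every $n$.*

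Two lemmas are needed. For weights $w_1,\dots,w_m\in\{\chi,1-\chi,1\}$, consider the following property of $\mathscr C$.

**Property $R(w_1,\dots,w_m)$.** For all $k$, $\theta\in(0,1)$, $\mu\in\mathscr P_k(\theta)$ and $c_j,h_j\in\mathbb R^k$, there is $\nu\in\mathscr C_k(\theta)$ with $M(\nu)=M(\mu)$, $Z(\nu)=Z(\mu)$, and
$$\mathbb E_\nu[w_j\,(c_j\cdot Xh_j)^2]\ge\mathbb E_\mu[w_j\,(c_j\cdot Xh_j)^2],\qquad 1\le j\le m.\tag{4.1}$$

By compactness, it is enough to verify this when $\mu$ is the law of $\Gamma\chi_0$ for a characteristic function $\chi_0$. The hypothesis of Theorem 4.2 is therefore Property $R$ with $m=0$.

### 4.1 Gaining one moment

**Lemma 4.3.** *For a stable class, $R(w_1,\dots,w_m)$ implies $R(w_1',\dots,w_m',\chi)$. Here $w_j'=\chi$ if $w_j=\chi$, and $w'_j=1$ otherwise.*

*Proof.* Let $\mu$ be the law of $Y_0=\Gamma\chi_0$ on $\mathbb T^k$, where $\int\chi_0=\theta$. Fix $c_j,h_j$ and a further pair $c,h$, where we may assume $|h|=1$. Put
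$$J(\nu)=\mathbb E_\nu[\chi\,(c\cdot Xh)^2],\qquad a=c\cdot Y_0h,$$
so that $J(\mu)=\int\chi_0a^2$. For small $t>0$ set
$$\theta_1=t,\quad\theta_2=t^2,\quad\delta=t(1-t),\quad\alpha=t^{1/4},\quad\theta'=\theta_2+\delta\theta .$$
We keep $t$ fixed until Step 5.

*Step 1. A geometry in $\mathbb R^{k+3}$.* Denote the coordinate vectors by $v_1,\dots,v_k,y_1,y_2,z$, and extend matrices in $\mathbb S^k$ by zero. Put
$$e_1=\alpha h+\sqrt{1-\alpha^2}\,y_1,\qquad e_2=y_2,\qquad p_1=\frac{y_1}{\sqrt{1-\alpha^2}},\qquad p_2=y_2 .$$
Then $e_1,e_2$ are orthonormal, $p_i\cdot e_j=\delta_{ij}$, and $p_i\perp\mathbb R^k$. For $v\in\mathbb R^k$ define
$$\tilde v=v-\alpha(h\cdot v)p_1 .$$
This vector is orthogonal to $e_1$, $e_2$ and $z$.

For $\varepsilon\ge0$, apply Lemma 2.2 with $\vartheta=\theta_2+\delta\chi_0$ and
$$\eta=\frac{e_1+\varepsilon az}{\sqrt{1+\varepsilon^2a^2}}\quad\text{where }\chi_0=1,\qquad \eta=e_2\quad\text{where }\chi_0=0 .$$
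We obtain the law $\mu_\varepsilon\in\mathscr P_{k+3}(\theta')$ of $X=\delta Y_0+(\chi-\vartheta)\eta\eta^{\rm T}$. For this field $X\tilde v=\delta Y_0v$. Also $\theta_1(1-\theta_1)=\delta$ and $e_1\cdot Y_0c=\alpha a$. Dominated convergence therefore gives, as $\varepsilon\to0$,
$$z\cdot M(\mu_\varepsilon)z=\varepsilon^2\big(\delta J(\mu)+o(1)\big),\qquad z\cdot Z(\mu_\varepsilon)\tilde c=\varepsilon\big(\alpha\delta^2J(\mu)+o(1)\big).\tag{4.2}$$

Apply $R(w_1,\dots,w_m)$ to $\mu_\varepsilon$ with the vectors $\tilde c_j,\tilde h_j$, and call the resulting measure $\nu_\varepsilon$. Along a sequence $\varepsilon\to0$, we have $\nu_\varepsilon\to\nu_*\in\mathscr C_{k+3}(\theta')$. The measure $\nu_*$ has the same $M,Z$ as $\mu_0$, and satisfies (4.1) relative to $\mu_0$. In particular, $Xz=0$ holds $\nu_*$-a.s.

*Step 2. The structure of $\nu_*$.* We use the translation method. Put
$$\sigma=(\chi-\theta_1)(\chi-\theta_2)>0,\qquad R_i=\frac{Xp_i}{\chi-\theta_i},\qquad R_{ij}=R_i\cdot e_j .$$
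Let $R_i^\perp$ be the component of $R_i$ orthogonal to $e_1,e_2$, and consider
$$
\begin{aligned}
W&=\sigma\big[(R_{11}+R_{22}-1)^2+(R_{12}-R_{21})^2+|R_1^\perp|^2+|R_2^\perp|^2\big]\\
&=\sigma\big[|R_1|^2+|R_2|^2-2R_{11}-2R_{22}+1\big]+2\,[Xp_1,Xp_2\,|\,e_1,e_2].
\end{aligned}
$$
The last term has mean zero by Proposition 2.1(ii). Every function of $\chi$ is affine in $\chi$, so the mean of the remaining terms depends only on $\theta',M,Z$. Under $\mu_0$ we have $R_1=\chi_0e_1$ and $R_2=(1-\chi_0)e_2$, hence $W=0$. Since $W\ge0$, it follows that $W=0$ holds $\nu_*$-a.s.

The symmetry of $X$ now gives $(\chi-\theta_1)R_{12}=(\chi-\theta_2)R_{21}$. Together with $R_{12}=R_{21}$, this forces $R_{12}=R_{21}=0$. Consequently $Xp_1=fe_1$ and $Xp_2=ge_2$, where
$$f=(\chi-\theta_1)R_{11},\qquad g=(\chi-\theta_2)(1-R_{11}).$$
The matrix $X-fe_1e_1^{\rm T}-ge_2e_2^{\rm T}$ annihilates $p_1,p_2,z$. Thus, $\nu_*$-a.s.,
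$$X=\delta Y+fe_1e_1^{\rm T}+ge_2e_2^{\rm T},\qquad Y\in\mathbb S^k.\tag{4.3}$$
Taking traces gives $R_{11}=\theta+\operatorname{tr}Y=:\psi$.

Let $Q$ have the columns $\delta^{-1/2}\tilde v_1,\dots,\delta^{-1/2}\tilde v_k,p_1,p_2$. Then $Q^{\rm T}XQ=\operatorname{diag}(Y,f,g)$, and Lemma 3.1 yields
$$\psi\in\{0,1\},\qquad\mathbb E_{\nu_*}[\chi\,|\,Y]=\theta_2+\delta\psi.\tag{4.4}$$
By stability, the law $\nu^t$ of $Y$ belongs to $\mathscr C_k(\theta)$.

*Step 3. The old moments.* By (4.3), $X\tilde v=\delta Yv$. Hence (4.4) gives
$$\tilde v\cdot M(\nu_*)\tilde v=\delta^2\,v\cdot M(\nu^t)v,\qquad\tilde v\cdot Z(\nu_*)\tilde v=\delta^2\,v\cdot\big[\theta_2M(\nu^t)+\delta Z(\nu^t)\big]v .$$
The same formulas relate $\mu_0$ to $\mu$. Therefore
$$M(\nu^t)=M(\mu),\qquad Z(\nu^t)=Z(\mu).\tag{4.5}$$
Regard each $w_j$ as an affine function of its argument. In the same way, the inequalities (4.1) become
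$$\mathbb E_{\nu^t}\big[w_j(\theta_2+\delta\psi)\,(c_j\cdot Yh_j)^2\big]\ge\int w_j(\theta_2+\delta\chi_0)\,(c_j\cdot Y_0h_j)^2dx.\tag{4.6}$$

*Step 4. The new moment.* Define a vector polynomial $V(X)$ by requiring, for all $b\in\mathbb R^{k+3}$,
$$b\cdot V(X)=-\sum_{l=1}^k[b,Xp_1,X\tilde v_l\,|\,e_1,\tilde v_l,\tilde c\,]-\delta(1-\theta)\,[b,Xp_1\,|\,e_1,\tilde c\,].$$
Proposition 2.1(ii) gives $\mathbb E_{\nu_\varepsilon}[Xz\cdot V(X)]=0$. Hence
$$z\cdot Z(\nu_\varepsilon)\tilde c=\mathbb E_{\nu_\varepsilon}\big[Xz\cdot(\chi X\tilde c-V(X))\big].$$
Apply the Cauchy–Schwarz inequality, insert (4.2), and let $\varepsilon\to0$. We obtain
$$\alpha^2\delta^3J(\mu)\le\mathbb E_{\nu_*}\big|\chi X\tilde c-V(X)\big|^2.\tag{4.7}$$

For a matrix of the form (4.3), the second rows of the determinants defining $V$ are $(f,0,0)$ and $(f,0)$. Expanding along them, and using $f(1-\psi)=0$, we find
$$V(X)=\delta f\big[\widetilde{Yc}-(\operatorname{tr}Y)\tilde c+(1-\theta)\tilde c\,\big]=\delta f\,\widetilde{Yc}\qquad\nu_*\text{-a.s.}$$
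Thus
$$\chi X\tilde c-V(X)=\delta\big[(\chi-f)Yc+\alpha f\,(h\cdot Yc)\,p_1\big],$$
and the two terms on the right are orthogonal.

Now $\chi-f=\theta_1$ when $\psi=1$, and $\chi-f=\chi$ when $\psi=0$. By (4.4),
$$\mathbb E_{\nu_*}[(\chi-f)^2\,|\,Y]=t^2,\qquad\mathbb E_{\nu_*}[f^2\,|\,Y]=\delta\psi .$$
Substituting in (4.7) and using (4.5) gives
$$J(\mu)\le\frac{J(\nu^t)}{1-\alpha^2}+\frac{t^2}{\alpha^2\delta}\,c\cdot M(\mu)c.\tag{4.8}$$

*Step 5. The limit $t\to0$.* Along a subsequence, $\nu^t\to\nu\in\mathscr C_k(\theta)$. By (4.5), $\nu$ has the required $M$ and $Z$. Since $\alpha\to0$ and $t^2/(\alpha^2\delta)\to0$, inequality (4.8) gives $J(\nu)\ge J(\mu)$.

If $w_j=\chi$, divide (4.6) by $\delta$ and use $\theta_2/\delta\to0$. In the other two cases, the weight in (4.6) tends to $1$. This gives (4.1) with the weights $w_j'$. $\square$

### 4.2 All quadratic moments

**Lemma 4.4.** *Assume the hypothesis of Theorem 4.2. For every $\mu\in\mathscr P_k(\theta)$, $0<\theta<1$, there is $\nu\in\mathscr C_k(\theta)$ such that*
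$$\mathbb E_\nu[\chi q]=\mathbb E_\mu[\chi q],\qquad\mathbb E_\nu[(1-\chi)q]=\mathbb E_\mu[(1-\chi)q]$$
*for all polynomials $q(X)$ of degree at most two.*

*Proof.* The map $X\mapsto-X$ exchanges $\theta$ with $1-\theta$ and $\chi$ with $1-\chi$. It sends $(M,Z)$ to $(M,M-Z)$. Hence the reflected class $-\mathscr C$ is stable and also has Property $R$ with no weights.

Apply Lemma 4.3 to $-\mathscr C$ a total of $m$ times, and reflect back. Then $\mathscr C$ has Property $R$ with $m$ weights $1-\chi$. After $m$ further applications, it has Property $R$ with $m$ weights $1$ and $m$ weights $\chi$.

Since $m$ is arbitrary and $\mathscr C_k(\theta)$ is compact, there is one $\nu\in\mathscr C_k(\theta)$ with the same $M,Z$ as $\mu$ such that
$$\mathbb E_\nu[w\,(c\cdot Xh)^2]\ge\mathbb E_\mu[w\,(c\cdot Xh)^2]\qquad\forall\,c,h\in\mathbb R^k,\ \ w\in\{1,\chi\}.$$
Sum over $c$ in any orthonormal basis. Both sides become $h\cdot Mh$ if $w=1$, and $h\cdot Zh$ if $w=\chi$. So all these inequalities are equalities.

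The functions $(c\cdot Xh)^2$ span the quadratic forms on $\mathbb S^k$. Indeed, they include $(\xi\cdot X\xi)^2$ and $(\xi\cdot X\xi-\eta\cdot X\eta)^2$, so their span contains every product $(\xi\cdot X\xi)(\eta\cdot X\eta)$. The moments of lower degree are fixed by $\theta$, by $\mathbb EX=0$, and by (2.1). $\square$

### 4.3 Proof of Theorem 4.2

Let $\mu$ be the law of $Y_0=\Gamma\chi_0$ on $\mathbb T^k$, with $\int\chi_0=\theta\in(0,1)$. We first show that $\mu\in\mathscr C_k$.

*Step 1. Labelling the values of $Y_0$.* Fix $r>0$. Choose a partition $\omega_1,\dots,\omega_N$ of $\mathbb T^k$, with $\chi_0$ constant on each piece, and matrices $Y_i$ such that
$$\Big\|Y_0-\sum_i\mathbf 1_{\omega_i}Y_i\Big\|_2\le r .$$
For small $t>0$ put $\vartheta=t(1+\chi_0)$ and $\theta'=t(1+\theta)$. Let $t_i\in\{t,2t\}$ be the value of $\vartheta$ on $\omega_i$.

Apply Lemma 2.2 in $\mathbb R^{k+N}$, taking for $\eta$ the $(k+i)$-th coordinate vector on $\omega_i$. We obtain an element of $\mathscr P_{k+N}(\theta')$, the law of
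$$\operatorname{diag}(tY_0,f_1,\dots,f_N),\qquad f_i=(\chi-t_i)\mathbf 1_{\omega_i}.$$
Let $\nu\in\mathscr C_{k+N}(\theta')$ be the measure given by Lemma 4.4. Every affine relation that holds on one phase of this model also holds on that phase $\nu$-a.s., because its square has integral zero there.

In particular, $\nu$ is concentrated on matrices $\operatorname{diag}(tY,f_1,\dots,f_N)$. Moreover, (3.1) holds with $\theta_1=2t$, $\theta_2=t$, and $f$ the sum of the $f_i$ with $t_i=2t$. Rescale the first block by Proposition 2.1(iii) and apply Lemma 3.1. The law $\nu^t$ of $Y$ belongs to $\mathscr C_k(\theta)$, and
$$\mathbb E[\chi\,|\,Y]=t(1+\psi),\qquad\psi=\theta+\operatorname{tr}Y.\tag{4.9}$$

Let $\mathbb E^1$ denote expectation under $\nu$ conditioned on $\chi=1$, and put $\psi_i=f_i/(1-t_i)$. In the model, $\psi_i=\mathbf 1_{\omega_i}$ on the event $\chi=1$. Put $m_i=t_i|\omega_i|/\theta'$, which is independent of $t$. Equality of moments gives $\sum_i\psi_i=1$ on that event, and
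$$
\begin{gathered}
\mathbb E^1\psi_i=m_i,\qquad\mathbb E^1[\psi_i\psi_j]=0\quad(i\ne j),\\
\mathbb E^1\Big|Y-\sum_i\psi_iY_i\Big|^2\le2r^2,\qquad\mathbb E[(1-\chi)f_i^2]\le4t^2 .
\end{gathered}\tag{4.10}
$$

*Step 2. The labels become nonnegative.* Fix $\phi\in C^2(\mathbb R)$ with $0\le\phi''\le2$, vanishing exactly on $[0,\infty)$. Then $\phi'\le0$ and $0\le\phi(x)\le x^2$. With $s=\theta'+\operatorname{tr}X$ and $\kappa=t^{1/3}$, consider
$$\Phi=(1-\kappa-s)\,\phi(f_i)+\tfrac13(s-1+\kappa)_+^3 .$$
This function is convex in the first block and in each $f_j$ with $j\ne i$. It is also convex in $f_i$, because its second derivative in that variable is
$$(1-\kappa-s)\phi''-2\phi'+2(s-1+\kappa)_+\ge0 .$$
For small $t$ we have $\Phi(0)=0$, so Lemma 2.3 gives $\mathbb E\Phi\ge0$. Since $s=\chi$ a.s., this implies
$$\kappa\,\mathbb E[\chi\phi(f_i)]\le\mathbb E[(1-\chi)\phi(f_i)]+\tfrac13\kappa^3\theta' .$$
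By (4.10),
$$\mathbb E^1\phi(f_i)\le\frac{4t}{\kappa}+\frac{\kappa^2}3\to0\qquad(t\to0).$$

Proposition 2.1(i) gives $\mathbb E|X|^4\le C\theta'$, with $C$ independent of $t$. Hence the conditional fourth moments of the $\psi_i$ are bounded. In any weak limit of their conditional laws we therefore have $\psi_i\ge0$, $\sum_i\psi_i=1$, and $\mathbb E[\psi_i\psi_j]=0$ for $i\ne j$. Such a vector is a.s. a coordinate vector. By (4.10), it is the $i$-th one with probability $m_i$.

*Step 3. Identification of $\mu$.* Let $\nu_r\in\mathscr C_k(\theta)$ be a subsequential limit of $\nu^t$ as $t\to0$, and let $F$ be $1$-Lipschitz on $\mathbb S^k$. By (4.9),
$$\mathbb E^1F(Y)=\frac1{1+\theta}\int(1+\psi)F\,d\nu^t .$$
By (4.10) and Step 2, the limit of this quantity is within $\sqrt2\,r$ of $\sum_i m_iF(Y_i)$. The same is true of $(1+\theta)^{-1}\int(1+\psi)F\,d\mu$. Hence
$$\Big|\int(1+\psi)F\,d(\nu_r-\mu)\Big|\le6r .$$
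Let $r\to0$ and use the compactness of $\mathscr C_k(\theta)$. Since $1+\psi\in\{1,2\}$, every limit of $\nu_r$ equals $\mu$. Thus $\mu\in\mathscr C_k$, and by closedness $\mathscr P_k(\theta)\subset\mathscr C_k$ for all $k$ and $\theta\in(0,1)$.

*Step 4. General Hessians.* Let $u\in C^\infty(\mathbb T^k)$. Apply Lemma 2.2 in $\mathbb R^{k+1}$ with $\vartheta=\frac12+\varepsilon\Delta u$, for small $\varepsilon>0$, and with $\eta$ the last coordinate vector. The resulting law belongs to $\mathscr C_{k+1}$, and its upper left block is $\varepsilon\nabla^2u$. By stability, the law of $\nabla^2u$ belongs to $\mathscr C_k$. Taking the closed convex hull gives $\mathscr C_k=\mathscr H_k$. $\square$

## 5 Composites of Small Contrast

### 5.1 From moments to one effective matrix

We attach to each composite a random matrix $X$ that depends only on its geometry. For a pure material, $X=0$. In the recursive step (1.1), let $\vartheta(y)$ be the fraction of the constituent placed at $y$, and let $\theta=\int\vartheta$. Let $u$ be a periodic solution of $\nabla\cdot(PP^{\rm T}\nabla u)=\vartheta-\theta$. For $y\in\omega_i$, set
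$$X=P^{\rm T}\nabla^2u(y)P+X_i,\tag{5.1}$$
where $X_i$ is the matrix of the $i$-th constituent, sampled independently of $y$.

By Proposition 2.1(iv), the law of $X$ belongs to $\mathscr H_n(\theta)$. We call it the *measure of the composite*. For a periodic $\chi$, it is the law of $\Gamma\chi$.

The next lemma is the classical small contrast expansion [11, Chapter 14], with a remainder that is uniform in the geometry.

**Lemma 5.1.** *Let $A_0=I$ and $A_1=I+\varepsilon D$, with $|\varepsilon|\,\|D\|\le\frac12$. Every composite of fraction $\theta$ satisfies*
$$\big\|C-\big(I+\varepsilon\theta D-\varepsilon^2DMD+\varepsilon^3D\,\mathbb E[\chi XDX]\,D\big)\big\|\le2\varepsilon^4\|D\|^4,$$
*where $\|\cdot\|$ is the operator norm.*

*Proof.* On the probability space used in (5.1), define recursively a closed subspace $\mathcal E$ of vector fields of mean zero. For a pure material, $\mathcal E=\{0\}$. In the recursive step, $\mathcal E$ is the orthogonal sum of $\{P^{\rm T}\nabla\varphi(y)\}$ and the spaces $L^2(\omega_i;\mathcal E_i)$. Induction in (1.1) gives
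$$e\cdot Ce=\min_{E\in\mathcal E}\mathbb E\big[(e+E)\cdot(I+\varepsilon\chi D)(e+E)\big].$$

Let $\Pi$ be the orthogonal projection onto $\mathcal E$. For a constant vector $v$, the projection of $\chi v$ onto the first summand is $P^{\rm T}\nabla^2uPv$. By induction, its projection onto the $i$-th remaining summand is $X_iv$. Thus $\Pi(\chi v)=Xv$. Solving the minimization problem gives
$$e\cdot Ce=e\cdot(I+\varepsilon\theta D)e-\varepsilon^2\big\langle(1+\varepsilon\Pi\chi D\Pi)^{-1}XDe,\;XDe\big\rangle_{L^2}.$$
Expand the inverse in a Neumann series and use $\|XDe\|_2\le|De|$. $\square$

**Theorem 5.2.** *Let $\mathscr C$ be a stable class with $\mathscr C_m\ne\mathscr H_m$ for some $m$. Then, for all sufficiently large $n$, the conclusions of Theorem 1.1 hold with the $d$-composites replaced by the composites whose measures belong to $\mathscr C_n$.*

*Proof.* By Theorem 4.2, there is a characteristic function $\chi$ on some $\mathbb T^k$, with mean $\theta\in(0,1)$, such that the law $\mu$ of $\Gamma\chi$ has a pair $(M,Z)$ not attained in $\mathscr C_k(\theta)$. The set of attained pairs is compact and convex. Hence there are $D',\Lambda'\in\mathbb S^k$ such that
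$$\operatorname{tr}\big[D'Z(\nu)+\Lambda'M(\nu)\big]>\operatorname{tr}\big[D'Z(\mu)+\Lambda'M(\mu)\big],\qquad\forall\nu\in\mathscr C_k(\theta).\tag{5.2}$$
After a small perturbation, we may assume that $D'$ is invertible.

Let $n\ge k+2$, and regard $\chi$ as a function on $\mathbb T^n$. Put
$$D=\operatorname{diag}(D',-1,1,\dots,1),\qquad\Lambda=\operatorname{diag}(\Lambda',KI),\qquad L(\nu)=\operatorname{tr}\big[DZ(\nu)+\Lambda M(\nu)\big].$$
The number $L(\mu)$ does not depend on $K$. We claim that, for $K$ large,
$$L(\nu)\ge L(\mu)+\frac1K\qquad\text{whenever }\nu\in\mathscr C_n(\theta'),\ \ |\theta'-\theta|\le\frac1K.\tag{5.3}$$
Otherwise, take violating measures as $K\to\infty$. Their matrices $M,Z$ are bounded, so the last $n-k$ diagonal entries of $M$ tend to zero. A limit measure is then concentrated on the upper left block. The law of that block belongs to $\mathscr C_k(\theta)$ and contradicts (5.2).

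Fix such a $K$, and put $\Sigma_\varepsilon=D^{-1}(I-\varepsilon\Lambda)D^{-1}$. For a composite with fraction $\theta'$ and measure $\nu$, Lemma 5.1 and $\operatorname{tr}M=\theta'(1-\theta')$ give
$$\operatorname{tr}(\Sigma_\varepsilon C)=\operatorname{tr}\big[\Sigma_\varepsilon(I+\varepsilon\theta'D)\big]-\varepsilon^2\theta'(1-\theta')+\varepsilon^3L(\nu)+O(\varepsilon^4),\tag{5.4}$$
uniformly over all composites. Together with (5.3), this proves (ii) with $c=1/(2K)$.

For (i), fix a small $\varepsilon\neq0$. Suppose that $C_j\to A^*$, where $C_j$ comes from a composite with fraction $\theta_j$ and measure in $\mathscr C_n$. Testing with the zero field gives $C_j\le I+\varepsilon\theta_jD$. Since $\chi$ is independent of $x_{k+1}$ and $x_{k+2}$,
$$A^*_{k+1,k+1}=1-\varepsilon\theta,\qquad A^*_{k+2,k+2}=1+\varepsilon\theta .$$
These two entries force $\theta_j\to\theta$. Then (5.3) and (5.4) give
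$$\liminf_{j\to\infty}\,\varepsilon^{-3}\operatorname{tr}\big[\Sigma_\varepsilon(C_j-A^*)\big]\ge c,$$
which is a contradiction. $\square$

### 5.2 Cells depending on $d$ variables

It remains to place all $d$-composites in a proper stable class. We use Šverák's construction [15]. For $d=2$, the subspace and test function below are those of Agazzi, Bruno, Guerra and Pasqualotto [1, Theorem 1.5].

**Lemma 5.3.** *Let $d\ge2$ and $m=d+1$. There is a polynomial $F$ on $\mathbb S^m$ with the following properties.*

(i) *$\int_{\mathbb T^d}F(X_0+H)\ge F(X_0)$ for every $X_0\in\mathbb S^m$ and every $H=P^{\rm T}\nabla^2uP$, where $P\in\mathbb R^{d\times m}$ and $u\in W^{2,p}(\mathbb T^d)$ for all $p<\infty$.*

(ii) *$\int_{\mathbb T^m}F(\nabla^2u)<F(0)$ for some $u\in C^\infty(\mathbb T^m)$.*

*Proof.* Let $\zeta_1,\dots,\zeta_m$ be the coordinate vectors, and put $\zeta_0=-\sum_{l\ge1}\zeta_l$. Let $\mathcal L$ be the span of the independent matrices $\zeta_l\zeta_l^{\rm T}$, $0\le l\le m$. It consists of the matrices whose off-diagonal entries are all equal. Since $m\ge3$, its only rank-one elements are the multiples of the $\zeta_l\zeta_l^{\rm T}$. Write
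$$X=\sum_{l=0}^mr_l(X)\,\zeta_l\zeta_l^{\rm T}+X^\perp,\qquad X^\perp\perp\mathcal L,$$
and define
$$p(X)=\prod_{l=0}^mr_l(X),\qquad F(X)=-p(X)+\beta\big(|X|^2+|X|^{2m}\big)+K|X^\perp|^2 .$$

For $u=-(2\pi)^{-2}\sum_l\cos(2\pi\zeta_l\cdot x)$ we have $\nabla^2u\in\mathcal L$ and $\int p(\nabla^2u)=2^{-m}$. So (ii) holds for a small $\beta>0$, independently of $K$. Fix this $\beta$.

To prove (i), take a unit vector $w\in\ker P$ and an index $j\ge1$ with $|\zeta_j\cdot w|\ge m^{-1/2}$. Let $\mathcal L_j$ be the span of the $\zeta_l\zeta_l^{\rm T}$ with $l\ne j$, and let $H'$ be the component of $H$ orthogonal to $\mathcal L_j$.

The Fourier coefficients of $H$ are multiples of matrices $\xi\xi^{\rm T}$ with $\xi\perp w$. If such a matrix lies in $\mathcal L$, it lies in $\mathcal L_j$. Compactness of the set of admissible unit vectors $(w,\xi)$ and Plancherel's theorem give, for every $\kappa>0$,
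$$\|H'\|_2^2\le\kappa\|H\|_2^2+K_\kappa\|H^\perp\|_2^2,\tag{5.5}$$
with $K_\kappa$ independent of $P$ and $u$.

Expand $p(X_0+H)-p(X_0)$ in the variables $r_l(H)$. The linear terms have mean zero. Consider a product $\prod_{l\in S}r_l(H)$ with $|S|\ge2$.

- If $j\in S$, the product vanishes on $\mathcal L_j$.
- If $j\notin S$, it agrees on $\mathcal L_j$ with a principal minor of $H$, computed in the basis dual to $\{\zeta_l\}_{l\ne j}$. This minor has mean zero.

In both cases the mean of the product is at most $C\int|H|^{|S|-1}|H'|$ in absolute value. Therefore
$$
\begin{aligned}
\Big|\int p(X_0+H)-p(X_0)\Big|&\le C\int(|X_0|+|H|)^{m-1}|H|\,|H'|\\
&\le\beta\Big(\int|X_0+H|^{2m}-|X_0|^{2m}\Big)+C_\beta\|H'\|_2^2 .
\end{aligned}
$$
The last step uses Young's inequality, $\int H=0$, and the pointwise bound
$$|X_0+H|^{2m}-|X_0|^{2m}-2m|X_0|^{2m-2}X_0:H\ \ge\ c_m(|X_0|+|H|)^{2m-2}|H|^2 .$$
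Choose $\kappa=\beta/C_\beta$ in (5.5) and $K=C_\beta K_\kappa$. This gives (i). $\square$

*Proof of Theorem 1.1.* A $1$-composite is also a $2$-composite, so assume $d\ge2$. With $F$ from Lemma 5.3, set
$$\mathscr C_n=\big\{\nu\in\mathscr H_n:\ \mathbb E_\nu F(Q^{\rm T}XQ)\ge F(0)\ \text{ for all }Q\in\mathbb R^{n\times m}\big\}.$$
This is a stable class, and $\mathscr C_m\ne\mathscr H_m$ by Lemma 5.3(ii).

Induction in (5.1), using Lemma 5.3(i) with the matrix $PQ$, shows that every $d$-composite satisfies $\mathbb EF(X_0+Q^{\rm T}XQ)\ge F(X_0)$ for all $X_0$ and $Q$. Its measure therefore belongs to $\mathscr C_n$, and Theorem 5.2 applies. $\square$

### 5.3 The principal eigenvalue

*Proof of Theorem 1.2.* On the unit cube, every positive diagonal matrix $C_0$ has the normalized principal eigenfunction $y=\prod_i\sqrt2\sin\pi x_i$. For this function $\int\nabla y\,\nabla y^{\rm T}=\pi^2I$, so $\lambda_C\le\pi^2\operatorname{tr}C$ for every positive definite $C$.

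The normalized principal eigenfunction $y_C$ satisfies $\|y_C-y\|_{H^1}\le K\|C-C_0\|$, uniformly for $C,C_0$ in a compact set of positive definite matrices (see [9, Section 2]). Since
$$\lambda_C\ge\lambda_{C_0}+\int\nabla y_C\cdot(C-C_0)\nabla y_C\,dx,$$
we conclude that
$$\lambda_C=\pi^2\operatorname{tr}C+O(\|C-C_0\|^2).\tag{5.6}$$

Take the data of Theorem 1.1. Choose an orthogonal matrix $O$ such that, with $B=O\Sigma_\varepsilon^{1/2}$, the matrix $C_0=B(I+\varepsilon\theta D)B^{\rm T}$ is diagonal. By (1.1), the map $C\mapsto BCB^{\rm T}$ carries the sets $G_\theta$ and $G^d_\theta$ of the pair $(I,I+\varepsilon D)$ onto those of the pair
$$\big(BB^{\rm T},\ B(I+\varepsilon D)B^{\rm T}\big).$$
By Lemma 5.1, these images lie within $O(\varepsilon^2)$ of $C_0$. Thus (5.6) gives
$$\lambda_{BCB^{\rm T}}=\pi^2\operatorname{tr}(\Sigma_\varepsilon C)+O(\varepsilon^4),\qquad C\in G_\theta .$$
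Theorem 1.1(ii) now yields the statement about minima for small $\varepsilon>0$, and the statement about maxima for small $\varepsilon<0$. $\square$

## 6 Concluding Remarks

The description of the $H$-closure by laminates, valid for ordered pairs and in the plane, does not extend to all pairs of conductors. The failure occurs on an open set of pairs. Indeed, by (1.1), a relative perturbation of $A_0,A_1$ of size $\tau$ changes every effective matrix by a relative amount at most $\tau$.

Theorem 5.2 also limits what could replace laminates. Let $F$ be any continuous function of polynomial growth that violates Jensen's inequality at $0$ for some periodic Hessian. The measures satisfying $\mathbb EF(Q^{\rm T}XQ)\ge F(0)$ for all $Q$ form a proper stable class. Hence some effective matrix of two conductors can be approached only by microstructures that violate this inequality.

The dimension produced by our proof is very large, and we have not estimated it. Whether $G^1=G$ for every pair of conductors in $\mathbb R^3$ is not decided here. Finally, Theorem 1.2 concerns a body made of one homogeneous composite. It makes no assertion about designs whose microstructure varies from point to point, as in [9].
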